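# ON THE HODGE AND DE RHAM COHOMOLOGY OF BIRATIONAL MINIMAL MODELS

Claude

*Autonomous unpublished manuscript*

## Introduction

A birational class may contain many minimal models, and one would like to know how much of their cohomology depends only on the class. For smooth models over $\mathbf C$, the Betti numbers do, by Batyrev [Ba] in the Calabi–Yau case and by Wang [Wa] in general. So do the Hodge numbers (Kontsevich, see [DL, It]) and the integral cohomology groups (see [Mc, SS]). In positive and mixed characteristic, Hodge and de Rham cohomology carry torsion information which point counting cannot detect. We show that this information is also shared.

**Theorem A.** *Let $R$ be a discrete valuation ring. Let $X$ and $X'$ be smooth projective $R$-schemes with geometrically connected fibers and nef relative canonical bundles. If their generic fibers are birational, then for all $a,b,m$ there are isomorphisms of $R$-modules*
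$$H^b(X,\Omega^a_{X/R})\cong H^b(X',\Omega^a_{X'/R}),\qquad H^m_{\rm dR}(X/R)\cong H^m_{\rm dR}(X'/R).$$
*In particular, birational smooth projective minimal models over any field, in any dimension, have the same Hodge numbers and the same de Rham Betti numbers.*

The last statement is the case of a constant family over $k[[\pi]]$. We deduce Theorem A from a relative result, which also covers flops and pairs of projective crepant resolutions. For an interval $I\subset\mathbf Z$, let $\Omega^I$ be the part of the relative de Rham complex in degrees belonging to $I$.

**Theorem B.** *Let $X$ and $X'$ be smooth projective $R$-schemes with geometrically connected fibers, K-equivalent over a projective $R$-scheme $S$. Suppose that $K_X$ or $-K_X$ is nef over $S$. Then $H^m(X,\Omega^I)\cong H^m(X',\Omega^I)$ for all $m$ and $I$.*

The closest earlier work is that of Annala, Satriano and Sundbo [ASS], on a question of de Fernex and Mere. Over a field of characteristic $p$, they prove the equality of Hodge numbers for birational Calabi–Yau varieties of dimension at most four. Assuming resolution of singularities, they obtain it for all K-equivalent varieties, together with the de Rham and crystalline analogues.

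Resolution over perfect fields has very recently been announced (see [JS] and Remark 2 there). Granting this, [ASS] gives the field case of our theorems, without any nefness hypothesis. Our proof uses no resolution in dimension greater than two. Over a discrete valuation ring, the method of [ASS] needs motives built from *smooth* projective $R$-schemes, which resolution would not supply. The Hodge numbers of the two fibers determine only the rank of $H^b(X,\Omega^a)$ and the number of its cyclic torsion summands. Theorem A also matches the lengths of these summands.

The proof builds one complex over a power series ring in two variables, out of formal discs in an open set common to $X$ and $X'$. Each of the two models gives a filtration of this complex. Each filtration computes the generic length of its cohomology in terms of that model.

This plan is borrowed from McLean's Floer-theoretic argument [Mc]. Formal loops, and their relation to the chiral de Rham complex of [MSV], are due to Kapranov and Vasserot [KV]. The finite dimensional models follow Drinfeld [Dr]. The differential is modeled on Borisov's construction for toric varieties [Bo], and the use of weights on Teleman's [Te]. For another algebraic version of Floer theory, see [Bu].

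## §1 Birational Geometry

Let $n$ be the relative dimension, $\pi$ a uniformizer, and $k$ the residue field. We may take $I\subset[0,n]$. After an extension of $R$ of ramification index one, we may assume that $R$ is complete and $k$ is algebraically closed.

**Definition 1.1.** Let $X\dashrightarrow X'$ be birational over $R$, and let $\phi,\phi'$ be the projections from the normalization $\Gamma$ of its graph. The map is a *K-equivalence* if $\phi^*{\rm div}_X\,\omega=\phi'^*{\rm div}_{X'}\,\omega$ for a nonzero rational relative $n$-form $\omega$.

The following is the argument of [Wa, §1].

**Lemma 1.2.** *If $K_X$ and $K_{X'}$ are nef, every birational map is a K-equivalence. Every K-equivalence identifies an open set $X^0\subset X$ with an open set of $X'$, both complements having codimension at least two.*

*Proof.* Write $K_\Gamma=\phi^*K_X+F=\phi'^*K_{X'}+F'$. Since $X$ and $X'$ are regular, $F$ and $F'$ are effective, and their components are exactly the exceptional divisors of $\phi$ and $\phi'$ [Ko, §2.1]. So $F=F'$ implies the second assertion.

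In the nef case, $F'-F$ is $\phi'$-nef and $\phi'_*(F-F')\ge0$. By the negativity lemma (see [BM, §2] for excellent schemes), these two conditions imply $F\ge F'$. By symmetry $F=F'$. Q.E.D.

Thus Theorem B implies Theorem A. If ${\rm char}\,k=0$, the modules in Theorem B are free, with ranks determined by the Hodge numbers of the generic fiber [De, 5.5], and Kontsevich's theorem applies. So we assume ${\rm char}\,k=p>0$.

**1.3. A common open set.** Choose an affine open $U\subset X^0$ which meets the special fiber and has étale coordinates $z=(z_1,\dots,z_n)$. Shrink it so that it misses an ample divisor of $X$, an ample divisor of $X'$, and the pull-back $M$ of an ample divisor of $S$. Then $X-U$ and $X'-U$ are horizontal divisors whose components correspond.

Choose effective very ample divisors $H$ on $X$ and $H'$ on $X'$ with these supports. Let $G$ be the strict transform of $H'$ on $X$. Choose finite sets of generators
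$$x_0=1,x_1,\ldots\in H^0(X,\mathcal O(H)),\qquad x'_0=1,x'_1,\ldots\in H^0(X',\mathcal O(H'))=H^0(X,\mathcal O(G)).$$
Each set generates the algebra $\mathcal O(U)$. Put $K={\rm div}(dz_1\wedge\dots\wedge dz_n)$.

For an $R$-algebra $B$ and a monic $g\in B[t]$, let $O=\varprojlim B[t]/(g^m)$. A *disc* is a point $\gamma\in U(O[1/g])$. If $B$ is a field, $\gamma$ extends to maps from ${\rm Spec}\,O$ to $X$, $X'$ and $\Gamma$. For a divisor $D$ on $X$ or $X'$ supported outside $U$, let $\deg_\gamma D$ be the degree of $\gamma^*D$. The numbers $\deg_\gamma K$ and $\deg_\gamma M$ are the same on both models.

**Lemma 1.4.** *Let $B$ be a discrete valuation ring, and let $\gamma_\eta,\gamma_0$ be the fibers of a disc over $B$. There is an effective $1$-cycle $\beta$ on $X$, over the residue field of $B$, such that*
$$\deg_{\gamma_\eta}D-\deg_{\gamma_0}D=D\cdot\beta$$
*for all $D$ supported in $X-U$.*

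*Proof.* We may complete $B$. Then ${\rm Spec}\,O$ is regular of dimension two, and finitely many blow-ups at closed points turn $\gamma$ into a morphism $\tilde\gamma$ to $X$. The new special fiber is $C_0+C_1$, where $C_0$ is the strict transform and $C_1$ is effective and exceptional.

The support of $\tilde\gamma^*D$ is proper over $B$. Hence its intersection number with $C_0+C_1$ is its degree on the generic fiber. Take $\beta=\tilde\gamma_*C_1$. Q.E.D.

## §2 Residue Complexes

Fix $r\ge1$. Put $R_r=R/\pi^r$ and $e=p^r$, so that $e=0$ in $R_r$.

**2.1. Schemes of finite type.** For $V$ separated and of finite type over $R_r$, let $\mathcal K_V$ be the residual complex representing the relative dualizing complex. Put
$$\mathcal F(V)={\rm Hom}(\Omega^\bullet_{V/R_r},\mathcal K_V)=\bigoplus_{y\in V}\mathcal F_y .$$
This is the de Rham–residue complex of [EZ, Ye].

Concretely, let $V$ be closed in a smooth scheme $P$, with ideal $\mathcal I$, and let $y$ have codimension $b$ in $P$. Then $\mathcal F_y$ is the part of $H^b_y(\Omega_P^\bullet)$ killed by $\mathcal I$ and $d\mathcal I$. There are two anticommuting differentials, the Cousin differential $\partial$ and the de Rham differential $\nabla$. We give an element of $H^b_y(\Omega^a_P)$ the *index* $b-a$. It is independent of $P$, and its parity governs all signs. For smooth $V$ we have the Cousin resolution of $\Omega^\bullet_V$.

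We use three operations from duality theory ([Ha, VI–VII], [Co]; cf. [CR, §2]):

- proper push-forward;
- smooth pull-back, which takes $\mathcal F_y$ to the summands at the generic points over $y$;
- exterior product.

They are functorial, linear over forms, compatible with indices and with $\partial$, and satisfy smooth base change. Push-forward and pull-back commute with exterior products.

They also commute with $\nabla$. This is clear for pull-backs and products. On a summand $\mathcal F_y$, push-forward is a composite of Gysin maps
$$\omega\mapsto\begin{bmatrix}df_1\wedge\dots\wedge df_c\wedge\omega\\ f_1,\dots,f_c\end{bmatrix}$$
and residues in one variable with monic denominator. Both commute with $\nabla$.

The module $\mathcal F_y$ depends only on the infinitesimal neighborhoods of $y$. In particular, it is unchanged by an étale map with trivial residue field extension. For an $R$-scheme $V$ we write $\mathcal F(V)$ for $\mathcal F(V\otimes R_r)$.

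**Lemma 2.2.** *Let $Z$ be reduced, quasi-projective, flat and generically smooth over $R$. There is a class $[Z]\in\mathcal F(Z)$ of index zero, supported at the generic points of $Z_k$ and killed by $\partial$ and $\nabla$. It equals $1$ on the smooth locus, is additive over irreducible components, and is compatible with smooth pull-backs and products.*

*Proof.* Let $Z$ be integral, and closed of codimension $c$ in a smooth $R$-scheme $P$. By depth, sections of $\mathcal H^c_Z(\Omega^\bullet_{P/R})$ are determined at the generic point, and extend across subsets of codimension two in $Z$. Where $Z$ is regular it is a local complete intersection, and the symbol above, with $\omega=1$, gives a section.

Apply this to the normalization of $Z$, embedded in some $P\times\mathbf P^N$, and push forward to $P$. The result is a global section on $Z$ which is generically the symbol. It is closed, killed by $\mathcal I$ and $d\mathcal I$, and compatible with pull-backs and products, since all this can be checked generically.

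Now reduce modulo $\pi^r$. Since $Z_k$ has pure codimension $c$ in $P_k$, we obtain a Cousin cocycle. Q.E.D.

**2.3. Placid schemes** (cf. [Dr, Ra]). Call $W$ *placid* if $W=\varprojlim W_m$, where the $W_m$ are separated of finite type and the transition maps are affine space bundles. Finitely presented subschemes of placid schemes are placid.

Call a morphism from $W$ to a scheme of finite type *submersive* if it has the infinitesimal lifting property for Artin local algebras with algebraically closed residue field. Points of $W_m$ with values in such algebras lift to $W$. So a submersive morphism factors through a smooth morphism from some $W_m$. In particular, any two presentations of $W$ interleave by smooth maps. Therefore
$$\mathcal F(W)=\varinjlim\mathcal F(W_m)=\bigoplus_y\mathcal F_y$$
is intrinsic. Here $y$ runs over the *stable points* of the special fiber, that is, the generic points of inverse images of irreducible closed subsets of the $W_m$.

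A morphism $W'\to W$ is submersive if each $W'\to W_m$ is, and it then has a pull-back. The other operations pass to the limit as well. For a union of placid schemes along finitely presented closed immersions, we define $\mathcal F$ as the union under push-forward.

The arc scheme $JX$ is placid. *Stable points of bounded codimension in $JX_k$ have bounded contact with $H$.* Otherwise the decreasing closed sets $\{{\rm ord}\,H\ge l\}$ would have a common irreducible component for large $l$. This is impossible, since an arc can be moved out of $H$ without changing a prescribed finite jet.

**Lemma 2.4.** *Let $P$ be smooth and affine over $R_r$ with a $\mathbf G_m$-action, and let $\mathcal V$ be an equivariant vector bundle. The $R^\times$-invariants of the Cousin complex of $\mathcal V$ resolve the weight zero part of $\Gamma(P,\mathcal V)$.*

*Proof.* Since $k$ is infinite, a submodule of a graded module which is stable under a subgroup of finite index in $R^\times$ is graded. So invariant elements are supported at homogeneous primes $\mathfrak p$.

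Let $N^i$ be the $i$-th local cohomology at $\mathfrak p$ of the homogeneous localization of $\mathcal V$. There, a homogeneous ideal not contained in $\mathfrak p$ is the unit ideal. Applied to annihilators, this shows $N^i\subset N^i_{\mathfrak p}$. Hence $N^i=0$ for $i\ne{\rm ht}\,\mathfrak p$. Applied to ideals of denominators, it shows that the invariants of $N^i_{\mathfrak p}$ are the weight zero elements of $N^i$.

The spectral sequence for the filtration by codimension of invariant supports now gives the result. Q.E.D.

## §3 Discs and Formal Loops

**3.1. Spaces of discs.** For $d=(d_1,d_2)\in\mathbf N^2$, let $Q_d$ classify triples $(q,q',\gamma)$. Here $q,q'$ are monic polynomials of degrees $d_1,d_2$, and $\gamma$ is a disc for $g=tqq'$ such that
$$q\,x_i(\gamma)\in O,\qquad q'x'_j(\gamma)\in O\qquad\text{for all }i,j.$$
Define $Q^\circ_d$ in the same way, but with $g=qq'$ and $g(0)$ invertible.

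Multiplying $q$ and $q'$ by $t$ is a finitely presented closed immersion $Q_d\subset Q_{d+(1,1)}$. For $d\in\mathbf Z^2$ put $Y_d=\bigcup_N Q_{d+(N,N)}$. On $Y_d$ we divide by $t^N$, and regard $q,q'$ as monic Laurent polynomials of degrees $d_1,d_2$. A point is *central* if both are powers of $t$. The group $\mathbf G_m$ acts on these spaces by rescaling $t$.

**Lemma 3.2.** *The functors $Q_d$ and $Q_d^\circ$ are placid schemes. For large $m$, the group $(g^mO)^n$ acts on them by translating $z(\gamma)$, and each is the product of this group with a slice $\Sigma_m$ of finite type.*

*Proof.* Write $\mathcal O(U)=R[z,v]/(\Phi)$, with as many equations as variables $v$ and with $\partial\Phi/\partial v$ invertible. On $Q_d$, the entries of $z(\gamma)$ and $v(\gamma)$ lie in $g^{-c}O$ for a fixed $c$. The inverse Jacobian is given by polynomials in $z,v$, so it also has bounded poles.

Newton's method therefore gives a constant $c'$ with the following property. Suppose $z,v_0$ have entries in $g^{-c}O$, and $\Phi(z,v_0)\equiv0\bmod g^l$ with $l>2c'$. Then there is a solution $v\equiv v_0\bmod g^{l-c'}$, and it is the only solution congruent to $v_0$ modulo $g^{c'+1}$. This defines the action.

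A slice is given by requiring the entries of $g^cz(\gamma)$ to be polynomials of degree less than $(m+c)\deg g$. A point of the slice is determined by $q,q',z$ and $v\bmod g^l$, for a fixed large $l$. These finitely many parameters are subject to closed conditions: the polynomial representative of $v$ must be an approximate solution, and the resulting exact solution must be congruent to it and satisfy 3.1. So $\Sigma_m$ is a scheme of finite type. The same proof applies to $Q_d^\circ$. Q.E.D.

We normalize dimensions by subtracting $mn\deg g$ from dimensions in $\Sigma_m$. The resulting integer $\dim y$, for a stable point $y$, is independent of $m$ and $N$.

**3.3. Gluing.** Multiplication of coprime monic polynomials is étale. By the Chinese remainder theorem, its base change gives étale maps
$$\mu\colon (Y_d\times Q^\circ_f)_{\rm disj}\to Y_{d+f},\qquad \mu\colon (Q^\circ_f\times Q^\circ_{f'})_{\rm disj}\to Q^\circ_{f+f'},$$
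where the subscript means that the two polynomials $g$ are coprime. These maps are associative, and normalized dimensions add.

Separating the root $0$ from the other roots, every point of $Y_d$ has a unique preimage with central first component, for a unique $f$. The residue field of this preimage is unchanged.

**3.4. Honest discs.** For $u,w\in\mathbf Z$, let $Z_d^{u,w}\subset Y_d$ be the locus where $\gamma$ extends to ${\rm Spec}\,O\to X$ with
$$\gamma^*H={\rm div}(t^{-u}q),\qquad \gamma^*G={\rm div}(t^{-w}q').$$
Define $Z^\circ_f\subset Q_f^\circ$ similarly, with $u=w=0$.

These are finitely presented locally closed subschemes. To see this, choose $l$ such that $lH\pm G$ are globally generated. For $\varphi\in H^0(X,\mathcal O(\alpha H+\alpha'G))$ put $\hat\varphi=(t^{-u}q)^\alpha(t^{-w}q')^{\alpha'}\varphi(\gamma)$. Let $\varphi$ run through the $x_i$ and through generators for $(\alpha,\alpha')=(l,\pm1)$. The locus is then given by a closed condition and an open condition:
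$$\text{all }\hat\varphi\text{ lie in }O;\qquad\text{the }\hat x_i\text{ generate the unit ideal.}\tag{3.5}$$

**Lemma 3.6.** *The schemes $Z_d^{u,w}$ and $Z_f^\circ$ are submersive over $R$, of normalized relative dimension $-\deg_\gamma K$ at $\gamma$. The closure $\bar Z_f$ of $Z^\circ_f$ in $Q_f^\circ$ is unchanged if the roles of $X$ and $X'$ are exchanged. Moreover,*
$$\mu^*[\bar Z_{f+f'}]=[\bar Z_f]\times[\bar Z_{f'}].\tag{3.7}$$

*Proof.* Over an Artin algebra $B$ as in 2.3, $O$ is a product of rings $B[[t-t_i]]$. Arcs in the smooth scheme $X$ lift, and Weierstrass preparation then determines $q$ and $q'$. This proves submersivity.

It also identifies the tangent space with $H^0(\gamma^*T_{X/R})$. The orbit of $(g^mO)^n$ is tangent to the lattice spanned by the $g^m\partial/\partial z_i$. That lattice has colength $mn\deg g-\deg_\gamma K$, which gives the dimension.

By flatness, $\bar Z_f$ is the closure of its generic fiber. Take a geometric point of the generic fiber of $Z_f^\circ$. Translate each of its arcs, in local coordinates on $X$, by independent formal parameters $\epsilon_1,\dots,\epsilon_n$. Each resulting family of arcs maps flatly to $X$. So the preimage of $X-X^0$ has dimension at most $n-1$, and it is finite over the $n$-dimensional parameter space. The generic translate therefore lies in $X^0$.

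Thus discs in $X^0$ are dense in $Z^\circ_f$, and for these the definition is symmetric. Finally, $\mu^{-1}Z^\circ_{f+f'}=(Z^\circ_f\times Z^\circ_{f'})_{\rm disj}$, so (3.7) follows from Lemma 2.2. Q.E.D.

For a central point $y\in Y_d$ put
$$u=d_1-\deg_yH,\qquad u'=d_2-\deg_yH',\qquad w=d_2-\deg_yG.$$
Then $y\in Z_d^{u,w}$. The difference $u'-w$ is the order of the arc along the base ideal of the $x'_j$ on $X$. In particular, $0\le u'-w\le\deg_yG$.

**3.8. Formal loops.** We now work over $R_r$. Let $L^{u,w}$ classify maps $\gamma\colon{\rm Spec}\,B((t))\to X$ together with invertible $B[[t]]$-lattices
$$\Lambda\subset\gamma^*\mathcal O(H),\qquad\Lambda'\subset\gamma^*\mathcal O(G).$$
We require that, modulo some finitely generated nilpotent ideal, $\gamma$ is an arc and the lattices are $t^{-u}$ and $t^{-w}$ times those defined by this arc. Thus $L^{u,w}$ is a formal thickening of $JX$.

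Let $V\subset X$ be an affine open set with étale coordinates, on which $\mathcal O(H)$ and $\mathcal O(G)$ are trivial. Separate the nilpotent polar parts of the coordinates, as in [KV, §1]. Write $\Lambda=\lambda^{-1}B[[t]]$ with
$$\lambda=t^u(1+\text{a nilpotent polar part}),$$
and similarly for $\Lambda'$. This gives
$$L^{u,w}|_V=JV\times\mathfrak N,$$
where $\mathfrak N$ classifies $n+2$ nilpotent polar parts. It is the union of the finite schemes $\mathfrak N_N$ on which the poles have order at most $N$ and all coefficients have vanishing $eN$-th power.

Let $\mathcal Z_d^{u,w}\subset Y_d$ be the functor of points which lie in $Z_d^{u,w}$ modulo a finitely generated nilpotent ideal, and for which all $\hat\varphi$ lie in $O[1/t]$. Such a disc extends to ${\rm Spec}\,O[1/t]\to X$. Restriction along $O\to B[[t]]$, with the lattices generated by $q^{-1}$ and $q'^{-1}$, defines a map
$${\rm res}\colon\mathcal Z_d^{u,w}\to L^{u,w}.$$

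**Proposition 3.9.** (i) *The inverse image of $JV\times\mathfrak N_N$ under ${\rm res}$ is a finitely presented subscheme of one of the schemes $Q$ exhausting $Y_d$. It is submersive over $JV\times\mathfrak N_N$.*

(ii) *The central part of $Z_d^{u,w}$ is the inverse image of the set of arcs having contact orders $(d_1-u,d_2-w)$ with $(H,G)$. The map ${\rm res}$ identifies the formal completions of $Y_d$ and $L^{u,w}$ along these two sets.*

*Proof.* We have $O[1/t]/O=B((t))/B[[t]]$. By (3.5), the inverse image of $JV$ is therefore open in $Z_d^{u,w}$. The inverse image of $JV\times\mathfrak N_N$ lies in a neighborhood of finite order of it.

By the same equality, the $\hat\varphi$ and the $q'x'_j(\gamma)$ have poles of bounded order in $t$ there. These bounds define a finitely presented subscheme of that neighborhood in a fixed $Q$. This subscheme lies in $\mathcal Z_d^{u,w}$, and finitely many further equations cut out the inverse image.

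Over an Artin algebra, a lift of a given point of $\mathcal Z_d^{u,w}$ is the same as a lift of its formal loop at $0$ together with lifts of its arcs at the other roots of $g$. The latter always exist. This proves (i).

The first claim of (ii) is a count of degrees. On either completion, $\gamma$ is a point of $U(B((t)))$. Moreover, $\Lambda=q^{-1}B[[t]]$ for a unique $q=t^{d_1}+(\text{nilpotent lower terms})$, and likewise for $\Lambda'$. Since $O=B[[t]]$ in this situation, the two completions represent the same functor. Q.E.D.

So the central stable points $y$ of all the $Y_d$ with given $(u,w)$ correspond bijectively to the stable points of $JX_k\subset L^{u,w}$, with the same modules $\mathcal F_y$. By Lemma 3.6 and (i), the codimension of $y$ in $JX_k$ is
$$b(y)=-\dim y-\deg_yK.\tag{3.10}$$
By K-equivalence, this is also its codimension in $JX'_k$.

**3.11. A Koszul complex.** On $Y_d$, let $\Lambda$ and $\Lambda'$ be the free $B[[t]]$-modules generated by $q^{-1}$ and $q'^{-1}$. On $Y_d$ and on $L^{u,w}$ put
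$$E=\bigoplus_i\Lambda^{\otimes e}[1/t]/\Lambda^{\otimes e}\ \oplus\ \bigoplus_j\Lambda'^{\otimes e}[1/t]/\Lambda'^{\otimes e},\qquad s=\big(x_i(\gamma)^e,\ x'_j(\gamma)^e\big).$$
This is a union of equivariant vector bundles with an invariant section. Since $e=0$ in $R_r$, the coefficients of an $e$-th power have zero differential. So $E$ has a canonical flat connection, and $s$ is horizontal. These data are compatible with $\mu$ and ${\rm res}$.

Each element of $\mathcal F$ is killed by almost all coordinates of $s$. Hence $\mathcal F\otimes\bigwedge^\bullet E$ carries three anticommuting differentials $\partial$, $\nabla$ and $s\wedge$.

Replacing $q$ by $tq$ replaces $\Lambda$ by $t^{-1}\Lambda$. Together with the induced surjection on $E$, this defines a chain map $T$ which raises $u$ by one. Similarly, $q'\mapsto tq'$ defines $T'$, which raises $u'$ and $w$ by one.

An element of $\mathcal F_y\otimes\bigwedge^cE$, with $y$ central, has tridegree $(a,b,c)$ if $b=b(y)$ and its index is $b-a$. Its total degree is $a+b+c$. Let $A^{u,w}$ be the complex of $R^\times$-invariants in $\mathcal F(L^{u,w})\otimes\bigwedge^\bullet E$, truncated to $a\in I$. Let $A_+^{u,w}$ be the subcomplex supported on the closed set $u'\ge0$. Write $X_r=X\otimes R_r$.

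**Proposition 3.12.** *Let $u\ge0$.*

(a) *Each $H^m(A^{u,w})$ has finite length.*

(b) *For $w\ge0$, pull-back to $JX$ followed by push-forward gives $H^m(X_r,\Omega^I)\cong H^m(A^{u,w})$, compatibly with $T$ and $T'$.*

(c) *For fixed $w$ and large $u$, the map $T\colon A^{u,w}\to A^{u+1,w}$ is a quasi-isomorphism.*

(d) *The inclusion $A_+^{u,w}\subset A^{u,w}$ is a quasi-isomorphism. There is a $w_0(m)$, independent of $u$, such that $H^m(A^{u,w})=0$ for $w<-w_0(m)$.*

*Proof.* Only finitely many tridegrees occur in each total degree. So for (a)–(c) we may fix $a,c$ and consider $\partial$ alone. By Lemma 2.4, our complex consists of the global sections of a flasque resolution of a sheaf on $X_r$. Over $V$ as in 3.8, this sheaf is the part of weight zero and form degree $a$ in
$$\Omega^\bullet(JV)\otimes\mathcal F(\mathfrak N)\otimes{\textstyle\bigwedge^c}E_0 .$$
Here $E_0$ is free on the vectors $t^{-\nu}\lambda^{-e}$ and $t^{-\nu}\lambda'^{-e}$, $\nu\ge1$, in the summands of $E$.

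Give the coefficient of $t^l$ weight $l$. The three factors then have the following weights.

- $\Omega^\bullet(JV)$ has weights $\ge0$, with weight zero part $\Omega^\bullet(V)$.
- $\mathcal F(\mathfrak N)$ is the continuous dual of the forms in variables of negative weight. It has weights $\ge0$, with weight zero part $R_r$.
- The basis vectors of $E_0$ have weights $\nu+eu$ and $\nu+ew$.

Part (b) follows at once. In general, the weights in each factor are bounded below, and each weight space is finitely generated over $\mathcal O(V)$ or $R_r$. So the annihilators of the powers of the ideal of $JX$ give a finite filtration of our sheaf, with coherent quotients on $X_r$. This proves (a).

The map $T$ is surjective. Its kernel is spanned by terms containing a basis vector of weight greater than $eu$. The sum of all negative weights in $E_0$ depends only on $w$. So the kernel has no weight zero part for large $u$, which proves (c).

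At an invariant point $y$ with $u'<0$, some homogeneous coordinate of $s$ is a unit. The complex $(\mathcal F_y\otimes\bigwedge^\bullet E,\ s\wedge)$ is then equivariantly contractible. This gives the first part of (d). If $u'\ge0$, then $\deg_yG\ge-w$. By 2.3, $b(y)>m$ once $-w$ is large, and then $A_+^{u,w}$ vanishes in degree $m$. Q.E.D.

## §4 The Proof of Theorem B

**4.1. The differential.** Let $C$ be the module of families $c=(c_d)$, with $d\in\mathbf Z^2$ bounded below, such that $c_d\in\mathcal F(Y_d)\otimes\bigwedge^\bullet E$ is supported at central points. Using the preimages singled out in 3.3, extend $c$ to all points by
$$\hat c_d=\sum_f c_{d-f}\times[\bar Z_f].$$
By (3.7) and associativity,
$$\mu^*\hat c_{d+f}=\hat c_d\times[\bar Z_f]\qquad\text{for all }d,f.\tag{4.2}$$
Conversely, a family which is bounded below and satisfies (4.2) is the extension of its central part.

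Since $\partial[\bar Z_f]=0$, the operator $\partial$ preserves (4.2). It therefore induces an operator $\delta$ on $C$ with $\delta^2=0$. Explicitly, $\delta c$ is the central part of $\partial\hat c$.

The same construction on $X\times Y_d$ gives a module $C(X)$, with $b$ now the codimension in $X_k\times JX_k$. It contains a distinguished element. Let $\Delta_d\subset X\times Q_d$ be the closure of the graph of the map $Z^{0,0}_d\to X$, $\gamma\mapsto\gamma(0)$, and let $\Delta_d$ be empty for $d\notin\mathbf N^2$. By Lemma 2.2, the classes $[\Delta_d]$ satisfy (4.2). Their central part $\sigma\in C(X)$ is invariant and is killed by $\delta$ and $\nabla$. It is also killed by $s\wedge$, because $s$ vanishes on $Q_d$.

**4.3. The role of nefness.** The operator $\delta$ is a sum of terms. Each leads from a central point $y$ to a central point $y'$, through an irreducible component $Z$ of some $\bar Z_f$. Here $y'$ is an immediate specialization of a generic point of $\overline{\{y\}}\times Z_k$. Define the *jump* of the term by
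$$j(D)=\deg_yD+\deg_ZD-\deg_{y'}D,$$
where $\deg_Z$ is taken at the generic point. For the term of $\sigma$ at $y'$ coming from a component $\Delta$ of $\Delta_d$, put $j(D)=\deg_\Delta D-\deg_{y'}D$.

A specialization of stable points is realized by a discrete valuation ring: choose one on $\Sigma_m$ and take its Gauss extension in the remaining coordinates. Apply Lemma 1.4 first inside $Z$, and then to the specialization to $y'$. We find that
$$j(D)=D\cdot\beta$$
for an effective $1$-cycle $\beta$. This also holds for the terms of $\sigma$, and on $X'$.

In particular, a term of $\delta$ raises $u$ by $j(H)\ge0$ and $u'$ by $j(H')\ge0$. The terms of $\sigma$ have $u,u'\ge0$.

By Lemma 3.6, $\dim y'=\dim y-\deg_ZK-1$. So (3.10) gives
$$b(y')=b(y)+1+j(K).\tag{4.4}$$
In the same way, $b(y')=n+j(K)$ for a term of $\sigma$.

Let $\delta_0$ and $\sigma_0$ be the sums of the terms with $j(M)=j(K)=0$.

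**Lemma 4.5.** *We have $\delta_0^2=0$ and $\delta_0\sigma_0=0$.*

*Proof.* Let $\theta,\theta'\in R^\times$. Multiply the class of each component of $\bar Z_f$ and of $\Delta_d$ by $\theta^{\deg M}\theta'^{\deg K}$. Degrees add under gluing, so (3.7), (4.2) and the identities $\delta^2=0$, $\delta\sigma=0$ persist. Since $k$ is infinite, these identities hold separately for each value of the total jump $(j(M),j(K))$.

Every term has $j(M)\ge0$. If $j(M)=0$, then $\beta$ is contracted in $S$, so $j(K)$ has a fixed sign by hypothesis. Hence a composite of two terms has total jump $(0,0)$ only if both terms do. Q.E.D.

By (4.4), $\delta_0$ has tridegree $(0,1,0)$. It anticommutes with $\nabla$ and $s\wedge$, and commutes with $T$ and $T'$, because these operators preserve jumps. In each tridegree with $a\in I$, define
$$A=\prod_{u,u'\ge0}\Big(\bigoplus_{y}\mathcal F_y\otimes{\textstyle\bigwedge^\bullet}E\Big)^{R^\times},$$
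where $y$ runs over the central stable points with the given $(u,u')$.

For fixed $b$ the contact orders are bounded, so only finitely many $d$ occur for each $(u,u')$. Therefore $\delta_0+\nabla+s\wedge$ makes $A$ a complex of $R_r[[T,T']]$-modules.

By Lemma 3.6, (3.10) and K-equivalence, *the complex $A$ is symmetric in $X$ and $X'$.* We compute it using $X$, through the complete decreasing filtration by $u$.

**Proposition 4.6.** *We have ${\rm gr}^uA=\prod_wA_+^{u,w}$.*

*Proof.* The underlying modules agree by Proposition 3.9(ii), since $u'-w$ is bounded in each degree. So do $\nabla$ and $s\wedge$. A term of $\delta$ which preserves $u$ has $H\cdot\beta=0$. Then $\beta=0$, and the term belongs to $\delta_0$. It remains to identify these terms with $\partial$ on $L^{u,w}$.

Let $c$ be supported at a central point with invariants $(u,w)$. The closure of the support of $\hat c_d$ satisfies the closed condition in (3.5). The open condition in (3.5) holds at each of its central points having the same $u$. So we may compute along $Z_d^{u,w}$.

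There we claim that $\hat c_d={\rm res}^*c$, the pull-back being defined by Proposition 3.9(i). At central points this is Proposition 3.9(ii). At other points it follows from
$$\mu^{-1}\mathcal Z_d^{u,w}=(\mathcal Z_{d-f}^{u,w}\times Z_f^\circ)_{\rm disj},$$
since ${\rm res}\circ\mu$ factors through the first projection and $[\bar Z_f]=1$ on $Z_f^\circ$.

Thus $\partial\hat c_d={\rm res}^*\partial c$ along $Z_d^{u,w}$. Taking central parts for all $d$ gives the assertion. Q.E.D.

**Proposition 4.7.** *Every class in $H^m(A^{0,0})=H^m(X_r,\Omega^I)\subset H^m({\rm gr}^0A)$ lifts to $H^m(A)$.*

*Proof.* Form the analogue of $A$ from $C(X)$, truncated to $a\in I+n$. It is the complex of global sections of a bounded below complex $\mathcal A$ of flasque sheaves on $X_r$. The sections over an open set are the terms at points lying over that set.

The element $\sigma_0$ has tridegree $(n,n,0)$ and is killed by all three differentials. So $\alpha\mapsto\alpha\wedge\sigma_0$ is a map of complexes $\Omega^I_{X_r}\to\mathcal A[2n]$. Push-forward along the projective factor $X$ commutes with the construction of 4.1 and preserves jumps. We obtain maps
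$$H^m(X_r,\Omega^I)\to H^{m+2n}(\Gamma(\mathcal A))\to H^m(A).$$

A point of $\sigma_0$ with $u=0$ lies over a generic point of the special fiber of $Z_d^{0,0}$. By submersivity, it lies over the generic point of $JX_k$. Since it is central, $d=0$. So in ${\rm gr}^0$ the element $\sigma_0$ is the class of the graph of $JX\to X$.

Multiplication by this class is pull-back to $JX$ followed by push-forward along the graph. That description extends to the Cousin resolution of $\Omega^I_{X_r}$. Hence the composite to $H^m({\rm gr}^0A)$ is the map of Proposition 3.12(b). Q.E.D.

**4.8. End of the proof.** Consider the spectral sequence with
$$E_1^m=\bigoplus_{u\ge0}H^m({\rm gr}^uA)=\bigoplus_{u\ge0}\prod_wH^m(A^{u,w}).$$
By Proposition 3.12(b), its part with $w\ge0$ is
$$N^m=H^m(X_r,\Omega^I)\otimes R_r[[T']][T].$$
By Proposition 3.12(a), (c) and (d), the module $E_1^m$ is finitely generated over $R_r[[T']][T]$, and $E_1^m/N^m$ is killed by a power of $T'$. By Proposition 4.7, $N^m$ consists of permanent cycles. So all differentials vanish after inverting $T'$, and
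$$E_\infty^m[1/T']=N^m[1/T'].\tag{4.9}$$

Since $E_1^m$ is noetherian, the boundaries in each degree stabilize at a finite page. The filtration on $A$ is complete, so successive approximation shows that $H^m(A)$ is complete and separated, with graded module $E_\infty^m$. Lifting generators, we see that $H^m(A)$ is finitely generated over $R_r[[T,T']]$, and that its filtration satisfies $F^{u+1}=TF^u$ for large $u$.

For large $u$ the module $F^u$ has no $T$-torsion. Therefore the length of $H^m(A)$ at the minimal prime $(\pi)$ equals the generic length of $F^u/TF^u$ over $R_r[[T']]$. By (4.9),
$${\rm length}\ H^m(A)_{(\pi)}={\rm length}\ H^m(X_r,\Omega^I).$$
The left side is symmetric in $X$ and $X'$. Hence $H^m(X_r,\Omega^I)$ and $H^m(X'_r,\Omega^I)$ have the same length, for all $m$ and $r$.

Finally, write $\mathcal H^m=H^m(X,\Omega^I)$. Then
$${\rm length}\ H^m(X_r,\Omega^I)={\rm length}\ \mathcal H^m/\pi^r\mathcal H^m+{\rm length}\ \mathcal H^{m+1}[\pi^r].$$
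A finitely generated $R$-module is determined by the lengths of its reductions modulo all $\pi^r$. Descending induction on $m$ proves Theorem B, and with it Theorem A. Q.E.D.

## §5 Further Remarks

**5.1.** Over a field, the dimensions of all the $H^m(\Omega^I)$ determine the ranks of the maps in the long exact sequences relating them. So, under the hypothesis of Theorem B, corresponding terms of the two Hodge–de Rham spectral sequences have the same dimension on every page. In particular, degeneration at $E_1$ is a birational invariant of smooth minimal models.

**5.2.** The most natural statement would be Theorem B for an arbitrary K-equivalence over $R$. We have not proved this, nor the case in which the canonical bundles are nef only along the exceptional loci, as in [Wa]. In the proof of Theorem B, nefness enters only in Lemma 4.5. Without it, a curve of canonical degree zero may break into two curves of opposite nonzero degrees, and $\delta_0$ need not square to zero.

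**5.3.** Our isomorphisms come from a comparison of lengths and are not canonical. We make no claim about cup products or Frobenius structures.
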